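\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cP}{{\cal P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Bounded singular solutions of elliptic equations\\ for two-forms on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Background}

On an oriented $4$-manifold $X$, squaring a $2$-form gives each fibre of $\Lambda^2$ a quadratic form of signature $(3,3)$, defined up to scale. Donaldson \cite{D} used this to single out a class of nonlinear equations. One fixes a \emph{constraint manifold} $\cP\subset\Lambda^2$, fibred over $X$ with $3$-dimensional fibres, and looks for a $2$-form $\omega$ with
\begin{equation}\label{eq:main} d\omega=0,\qquad \omega\subset\cP. \end{equation}
We use his terminology.
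\begin{itemize}
\item $\cP$ has \emph{negative tangents} if the quadratic form is negative definite on the tangent spaces of the fibres. Then (\ref{eq:main}) is elliptic.
\item $\cP$ has \emph{negative chords} if $(\omega-\omega')^2<0$ for distinct points of a fibre. In our examples both conditions will hold.
\item $\cP$ is \emph{unimodular} if $\omega^2$ is constant on each fibre and is a volume form.
\item The \emph{Calabi--Yau constraint} of an almost-complex structure $J$ and a volume form consists of the positive $(1,1)$-forms with that square.
\end{itemize}

Let $X$ be compact and let $H^2_+\subset H^2(X;\R)$ be a maximal positive subspace. Proposition 1 of \cite{D} says that, for negative chords, each coset of $H^2_+$ contains the class of at most one solution. It also says that, for negative tangents, a solution persists under small deformations of $\cP$, with its class in the same coset. The main estimate of \cite{D} is Proposition 2. If $\cP$ has negative tangents, a smooth solution has bounds on all its derivatives provided that
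\begin{itemize}
\item[(H1)] $|\omega|\le K$, and
\item[(H2)] $\int_{B(r)}|\omega-\hat\omega|^2\le\gamma r^4$ for all balls of radius $r\le r_0$.
\end{itemize}
Here $\hat\omega$ is the value at the centre, extended by parallel transport, and $\gamma=\gamma(\cP,K)$ is small. The bounds are uniform over compact families of constraints. In particular they hold for any bounded equicontinuous family of solutions.

The natural question is whether (H1) alone is enough. It is enough for the Calabi--Yau constraint \cite{W,TWY,TWWY}. It is also enough for solutions on $\R^4$ invariant under a translation, with $\cP$ constant, since (\ref{eq:main}) then reduces to a scalar equation covered by the De Giorgi--Nash theorem. In this article we show that in general (H2) cannot be removed, even for unimodular constraints with negative chords.

Given $J$, call $\cP$ \emph{admissible} if it is unimodular, has negative tangents and chords, and agrees outside a compact set with the Calabi--Yau constraint of $J$ and some volume form.

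\begin{thm}\label{thm:main}
Let $(X,\Omega)$ be a compact connected symplectic $4$-manifold. There is a compatible $J$ such that the following hold for every $\epsilon_0>0$, with $H^2_+$ the space of self-dual harmonic forms for the metric of $(\Omega,J)$.
\begin{enumerate}
\item There is an admissible $\cP$ for which (\ref{eq:main}) has a weak solution $\omega_*$ in the class $[\Omega]$, with $|\omega_*-\Omega|\le\epsilon_0$, which is discontinuous at one point and smooth elsewhere. There is no smooth solution with class in $H^2_+$.
\item There is a smooth family $\cP_t$, $t\in[0,1]$, of admissible constraints, starting at the Calabi--Yau constraint of $(J,\Omega^2)$, with smooth solutions $\omega_t$ for $t<1$ such that $[\omega_t]\in H^2_+$ and $|\omega_t-\Omega|\le\epsilon_0$, but no sequence $\omega_{t_j}$ with $t_j\to1$ is equicontinuous. If $b^2_+(X)=1$ then $[\omega_t]=[\Omega]$.
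\item If $b^2_-(X)>0$, there is a single admissible $\cP$ with a sequence of smooth solutions $\omega_j$ such that $|\omega_j-\Omega|\le\epsilon_0$ and no subsequence is equicontinuous.
\end{enumerate}
\end{thm}

The third item says that Proposition 2 of \cite{D} is false without (H2). The second shows that the {\it a priori} bounds proposed in Conjecture 2 of \cite{D} fail even if an $L^\infty$ bound is added as a hypothesis. The source of all this is a scalar example.

\begin{thm}\label{thm:scalar}
There is a smooth, uniformly elliptic function $F$ on the $2\times2$ Hermitian matrices, and a function $\phi$ which is homogeneous of degree $2$ and smooth on $\C^2\setminus0$, such that $F(\phi_{i\bar j})=0$ on $\C^2\setminus 0$ and the matrix $(\phi_{i\bar j})$ is not constant.
\end{thm}

Thus $\phi$ is $C^{1,1}$ and not $C^2$, and Nirenberg's theorem on equations in two real variables has no analogue in two complex variables.

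The closest earlier work concerns equations for the real Hessian. The plan of choosing a function first, and extending the equation from the set of its Hessians, is due to Nadirashvili and Vl\u{a}du\c{t} \cite{NV1}. It gave singular solutions in dimension five in \cite{NTV}, and recently Kim \cite{K} found examples in dimension four. Kim starts from a function invariant under the Hopf action and repairs it along some exceptional circles, and he also perturbs the operator and the solution together. We follow these two ideas. But those examples do not give solutions of (\ref{eq:main}). Their Hessians have to fit in a hypersurface of a space of dimension at least ten. Ours must fit in a hypersurface of a $4$-dimensional space, which has the same dimension as the sphere $S^3$ of rays, so the Hessian map has folds and its sheets must agree exactly.

In Section 3 we arrange this on a solid torus, by means of a symmetry. In Section 4 we glue two such solid tori, with different symmetries, and prove Theorem \ref{thm:scalar}. The key point there is that every element of the cokernel of the linearised equation is detected by varying $F$. Sections 5 and 6 deduce Theorem \ref{thm:main}.

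\section{Equations for the complex Hessian}

Let $z,w$ be coordinates on $\C^2$. We identify a triple $H=(A,B,\xi)\in\R\times\R\times\C$ with the real $(1,1)$-form
$$\tfrac i2\left(A\,dz\wedge d\bar z+B\,dw\wedge d\bar w+\xi\,dz\wedge d\bar w+\bar\xi\,dw\wedge d\bar z\right),$$
and write $M$ for the space of these. Put $R=|\xi|^2$ and $\omega_1=(1,1,0)$. Then $H^2=Q(H)\omega_1^2$, where $Q=AB-R$. We have $M=\R\omega_1\oplus\Lambda^-$, and we scale the norm on $2$-forms so that $|\omega_1|=1$. Then
$$H=\tfrac12(A+B)\omega_1+H^-,\qquad Q(H)=\tfrac14(A+B)^2-|H^-|^2.$$
The \emph{boosts} $(A,B,\xi)\mapsto(cA,c^{-1}B,\xi)$, for $c>0$, preserve $Q$. For a real function $\phi$ we put
$$H\phi=2i\partial\bar\partial\phi=(4\phi_{z\bar z},4\phi_{w\bar w},4\phi_{z\bar w}).$$
A hypersurface $F=0$ in $M$ has negative tangents exactly when $F_AF_B>|F_\xi|^2$, which is also the condition for $F(H\phi)=0$ to be elliptic. For a function $F(A,B,R)$ the condition reads
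\begin{equation}\label{eq:ell} F_AF_B>RF_R^2. \end{equation}
Let $\sigma(z,w)=(\bar z,\bar w)$. If $\phi$ is $\sigma$-invariant then $H\phi(\sigma x)$ is obtained from $H\phi(x)$ by the reflection $\xi\mapsto\bar\xi$. Functions on $M$ or $\Lambda^-$ unchanged by this reflection will also be called \emph{invariant}.

\begin{lem}\label{lem:ext}
(a) A graph $A=\Psi(B,\xi)$ over a convex set, with negative tangents, has negative chords. The same holds with $A$ and $B$ exchanged.

(b) Suppose that a compact set $K\subset M$ has negative chords and lies in a hypersurface $S$ with negative tangents. Then near $K$ the hypersurface $S$ coincides with the graph $\{\zeta+m(\zeta)\omega_1\}$ of a function $m\in C_c^\infty(\Lambda^-)$ with $\sup|Dm|<1$. If $K$ and $S$ are invariant then $m$ can be taken invariant.
\end{lem}

In (a) the hypothesis is $\Psi_B<-|\Psi_\xi|^2$. Consider two points of the graph, and write $\Delta$ for differences. The case $\Delta B=0$ is clear. If $\Delta B>0$, the derivative of $\Psi$ along the segment is less than
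$$-|\Psi_\xi|^2\Delta B+2|\Psi_\xi||\Delta\xi|\le|\Delta\xi|^2/\Delta B,$$
so $\Delta A\,\Delta B<|\Delta\xi|^2$.

In (b), a small piece of $S$ is a graph over a ball in $\Lambda^-$ with gradient less than $1$. By compactness, some compact neighbourhood of $K$ in $S$ is the graph of a function with Lipschitz constant $\ell<1$. Extend this function to $\Lambda^-$ with the same constant, and truncate it between $\pm\ell\max(c-|\zeta|,0)$ for large $c$. Now mollify, and patch with the original function near the projection of $K$ using a fixed cut-off. The increase in the Lipschitz constant tends to zero with the mollification scale. Finally, average over the reflection.

We will also use the following obvious \emph{local principle}. If hypersurfaces $S_j$ converge in $C^1$ near a point where the limit has negative tangents, then for large $j$ they have negative chords in a fixed neighbourhood of that point.

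\section{A solution on a solid torus}

Let $\theta_1,\theta_2$ be the arguments of $z,w$, let $\partial_1,\partial_2$ be the corresponding derivatives, and put $y=\log|w/z|$. If $\phi=|z||w|f(y,\theta_1,\theta_2)$ then
\begin{equation}\label{eq:hess}
\begin{gathered}
A=e^{y}\big((1-\partial_y)^2+\partial_1^2\big)f,\qquad B=e^{-y}\big((1+\partial_y)^2+\partial_2^2\big)f,\\
\xi=e^{i(\theta_2-\theta_1)}(1-\partial_y-i\partial_1)(1+\partial_y+i\partial_2)f.
\end{gathered}
\end{equation}
We call $f$ the \emph{profile} of $\phi$. Take
$$f=a(y)+b(y)\cos\theta,\qquad\theta=2\theta_2-\theta_1,$$
and put $g=a-a''$. Then
\begin{equation}\label{eq:ab}
\begin{gathered}
A=A_0+e^y(b''-2b')\cos\theta,\qquad B=B_0+e^{-y}(b''+2b'-3b)\cos\theta,\\
\xi=e^{i(\theta_2-\theta_1)}\big(g+(3b-b'')\cos\theta-i(3b-b')\sin\theta\big),
\end{gathered}
\end{equation}
where $A_0=e^y(1-\partial_y)^2a$ and $B_0=e^{-y}(1+\partial_y)^2a$ satisfy
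$$A_0'=e^y(g-g'),\qquad B_0'=-e^{-y}(g+g').$$
So $A,B,R$ depend only on $y$ and $\cos\theta$.

Fix three smooth functions of $y$.
\begin{itemize}
\item A cut-off $\chi\geq 0$, equal to $1$ for $y\le-1$ and to $0$ for $y\ge0$.
\item $g_0>0$, with $\log g_0=\frac53\min(y,0)$ for $|y|\ge\frac1{10}$ and $0\le g_0'/g_0\le\frac53$.
\item $b_0>0$, equal to $e^y$ for $y\le1$, such that $\kappa=b_0'/b_0$ is nonincreasing and equal to $-1$ for $y\ge2$.
\end{itemize}
For small $\eps>0$ and $\beta\ge0$ set
$$g=g_0\,(1+\eps^3\chi e^{-2y})^{-2/3},\qquad b=\eps b_0\,(1+\beta\chi e^{2y}).$$
Let $a$ be the solution of $a-a''=g$ which equals $1$ for $y\ge\frac1{10}$, and let $\phi_1$ be the resulting function.

Put $\tau=e^{2y}=|w/z|^2$ and $n=\tau\cos\theta$. For $y\le-1$ we have $g=e^{3y}\hat g(\tau)$, where $\hat g=(\tau+\eps^3)^{-2/3}$. Hence $a=e^{-y}\hat a(\tau)$ with $\hat a''=-\hat g/4$, and
$$\phi_1=|z|^2\hat a(\tau)+\eps(1+\beta\tau)\,{\rm Re}(w^2\bar z)/|z|.$$
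This is smooth across $w=0$. So $H\phi_1$ is a smooth map on the open solid torus $Y$ of rays in $\{z\ne0\}$. In the same region (\ref{eq:ab}) gives
\begin{equation}\label{eq:core}
\begin{gathered}
A=A_0-\eps(1-3\beta\tau)n,\qquad B=B_0+12\eps\beta n,\\
R=4\eps^2\tau+\tau^3\hat g^2+4\eps\tau\hat g(1-3\beta\tau)n-12\eps^2\beta(2-3\beta\tau)n^2.
\end{gathered}
\end{equation}
Here $A_0=A_*+O(\tau^2)$ and $B_0=B_*-2\eps^{-2}\tau+O(\tau^2)$ are smooth functions of $\tau$ near $0$, for some constants $A_*,B_*$. Thus $G(\tau,n)=(A,B,R)$ is a proper map on the wedge $\{|n|\le\tau\}$, and it extends smoothly to a neighbourhood of the wedge.

\begin{prop}\label{prop:cap}
Let $\eps$ be small, and then let $\beta>0$ be small. Then $G$ is an immersion, $B>0$ on the wedge, and the images of any two distinct points of the wedge satisfy
\begin{equation}\label{eq:chord} \Delta A\,\Delta B<(\Delta\sqrt R)^2. \end{equation}
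The image of the wedge lies in a surface $F_1(A,B,R)=0$, and along this image $F_1$ satisfies (\ref{eq:ell}) and $\partial_AF_1>0$.
\end{prop}

Note that (\ref{eq:chord}) implies that $G$ is injective and that the image of $H\phi_1$ has negative chords. The proof has four steps, and $\beta=0$ in the first three.

\medskip\noindent{\it Step 1: the region $y\le1$.}
Here $b=\eps e^y$, so
$$A=A_0-e^yb\cos\theta,\qquad B=B_0,\qquad R=g^2+4gb\cos\theta+4b^2.$$
Put $\gamma=g'/g$. For $y\le-1$ we have $\gamma=3-\frac43\tau/(\tau+\eps^3)$, and on $[-1,1]$ we have $\gamma=g_0'/g_0+O(\eps^3)$. So $B_0$ is strictly decreasing, and we may regard $y$ as a function of $B$. The map $G$ is an immersion for $\tau>0$, and it is injective because $(A,B)$ determines $(\tau,n)$. Eliminating $\cos\theta$, we get
$$A=\Psi(B,R):=A_0+\frac{e^y}{4g}\,(g^2+4b^2-R).$$
At fixed $R$,
$$\partial_y\Psi=\frac{e^y}{4g}\big((5-3\gamma)g^2+4(3-\gamma)b^2-(1-\gamma)R\big).$$
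Since $B_0'=-e^{-y}g(1+\gamma)$, it follows that
$$-\Psi_B-R\Psi_R^2=\frac{e^{2y}\,{\cal D}}{16g^2(1+\gamma)},\qquad{\cal D}=(5-3\gamma)(4g^2-R)+16(3-\gamma)b^2.$$
For $y\le-1$ we have $5-3\gamma=-4\eps^3/(\tau+\eps^3)$, and so for all $R\ge0$
$${\cal D}\ge\frac{16\eps^2\tau^2}{\tau+\eps^3}\left(\frac43-\frac{\eps\tau}{(\tau+\eps^3)^{4/3}}\right)>0.$$
Now let $|y|\le1$ and $0\le R\le2$. Wherever $g_0'/g_0\ne\frac53$ we have $4g_0^2\ge4e^{-1/3}>2$. Hence ${\cal D}\ge\frac{64}3e^{-2}\eps^2-O(\eps^3)>0$.

So the graph of $\Psi$ has negative tangents over the convex set where $B_0(1)\le B<B_*$ and $|\xi|^2\le2$. On the image, $R\le(g+2b)^2\le2$. Lemma \ref{lem:ext}(a) now gives (\ref{eq:chord}) for points with $\tau>0$.

It remains to compare with the vertex, whose image is $(A_*,B_*,0)$. As $B\to B_*$,
$$\Psi(B,0)=A_0+\tau^2\hat g/4+\eps^2/\hat g\longrightarrow A_*+\eps^4.$$
Passing to the limit in the chord inequality gives $(A_*+\eps^4-A)(B_*-B)\le R$ at every other point of the graph. This implies (\ref{eq:chord}) for the vertex.

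\medskip\noindent{\it Step 2: the region $y\ge\frac12$.}
Here $a=g=1$. Put $N=b\cos\theta$ and $\nu=b''/b=\kappa'+\kappa^2\le1$. Then
\begin{equation}\label{eq:neck}
\begin{gathered}
A=e^y\big(1+(\nu-2\kappa)N\big),\qquad B=e^{-y}\big(1+(\nu+2\kappa-3)N\big),\\
R=\big(1+(3-\nu)N\big)^2+(3-\kappa)^2(b^2-N^2).
\end{gathered}
\end{equation}
The function $b$ and its derivatives are $O(\eps)$, uniformly in $y$. After a boost by $e^{-y}$, the derivatives of $(A,B,\sqrt R)$ with respect to $y$ and $N$ are therefore within $O(\eps)$ of
$$V_1=(1,-1,0),\qquad V_2=(\nu-2\kappa,\ \nu+2\kappa-3,\ 3-\nu).$$
We have $Q(V_1)=-1$. The component of $V_2$ orthogonal to $V_1$ is $(\nu-\frac32,\nu-\frac32,3-\nu)$, on which $Q=3\nu-\frac{27}4<0$. The direction which rotates $\xi$ is negative and orthogonal to both. So $G$ is an immersion here and the associated hypersurface has negative tangents. Moreover there is a $d_0>0$, independent of $\eps$, such that (\ref{eq:chord}) holds for pairs in this region with $|\Delta y|\le d_0$.

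\medskip\noindent{\it Step 3: the other pairs.}
Let the two points have coordinates $y\le\tilde y$, with $\tilde y\ge1$. We show that $\tilde A>A$ and $\tilde B<B$, which gives (\ref{eq:chord}). If $y\ge\frac12$ and $\tilde y-y>d_0$, this is clear from (\ref{eq:neck}) for small $\eps$. Suppose that $y\le\frac12$. Then $B\ge e^{-1/2}$, while $\tilde B\le e^{-1}+O(\eps)$. Also $A_0=e^y$ for $y\ge\frac1{10}$, and for smaller $y$
$$A_0(y)=e^{1/10}+\int_y^{1/10}e^{v}\big(g'(v)-g(v)\big)\,dv\le2e^{1/10}+O(\eps^3).$$
So $A\le2e^{1/10}+O(\eps)$, while $\tilde A\ge e-O(\eps)$, and $2e^{1/10}<e$.

\medskip\noindent{\it Step 4: the vertex.}
When $\beta=0$, condition (\ref{eq:ell}) degenerates at the vertex. The parameter $\beta$ corrects this. By (\ref{eq:core}), $(\tau,n)\mapsto(A,R)$ is a local diffeomorphism at $0$. So near the vertex the surface is a graph $B=\Theta(A,R,\beta)$, with $\Theta$ smooth and $\Theta_A(A_*,0,\beta)=-12\beta$. We need
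$${\cal E}=-\Theta_A-R\Theta_R^2$$
to be positive for $R\ge0$. If $\beta=0$ and $R>0$ then $\tau>0$, the surface is the graph of $\Psi$, and ${\cal E}>0$ by Step 1. So ${\cal E}\ge0$ for $\beta=0$ and $R\ge0$. Also $\partial_\beta{\cal E}=12$ at $(A_*,0,0)$. Hence, for all small $\beta>0$, we have ${\cal E}>0$ on a fixed convex neighbourhood of $(A_*,0)$ in the $(A,\xi)$-space. Lemma \ref{lem:ext}(a) gives (\ref{eq:chord}) on a fixed neighbourhood $\{\tau\le\tau_0\}$ of the vertex.

The parameter $\beta$ affects only the compact region $y\le0$. Away from the vertex, the immersion property and (\ref{eq:ell}) persist for small $\beta$, and so does (\ref{eq:chord}) for nearby pairs, by the local principle. For the other pairs in $\{y\le1\}$ the strict inequality (\ref{eq:chord}) persists by compactness, and the inequalities of Step 3 for $y\le\frac12$ have a definite margin. Positivity of $B$ also persists. Finally, a proper injective immersion of the wedge extends to an embedding of a neighbourhood, and we take a defining function $F_1$ of the appropriate sign. This proves Proposition \ref{prop:cap}.

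\medskip
We now fix $\eps$ and $\beta$, and make a particular choice of $F_1$ on the end. For $y\ge2$ we have $b=b_\infty e^{-y}$ for a constant $b_\infty$, and (\ref{eq:neck}) becomes
$$A=e^y(1+3N),\qquad B=e^{-y}(1-4N),\qquad R=1+4N-12N^2+16b^2.$$
Let ${\cal N}\subset M$ be the set where $A>0$ and both $AB$ and $R$ are close to $1$. On ${\cal N}$ the first two equations define $y$ and $N$ as functions of $(A,B)$. The function $N$ depends only on $AB=1-N-12N^2$. On the part of ${\cal N}$ where $y$ is large we take
\begin{equation}\label{eq:Finfty}
F_1=F_\infty-16b_\infty^2e^{-2y},\qquad F_\infty=R-AB-5N(AB).
\end{equation}
The domain $U\subset M$ of $F_1$ can be taken to be the union of this part of ${\cal N}$ with a bounded open set on which $B$ has a positive lower bound.

The function $F_\infty$ is unchanged by boosts and by exchanging $A$ and $B$. The function $|z||w|$, which has profile $1$, solves $F_\infty=0$. Along its image $\{A>0,\ AB=R=1\}$ the derivatives of $F_\infty$ with respect to $(A,B,R)$ are $(4B,4A,1)$, so (\ref{eq:ell}) holds. This image also has negative chords.

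\section{Gluing}

Give $Y$ a metric, invariant under $\sigma$ and the torus, which equals $dy^2+d\theta_1^2+d\theta_2^2$ for $y\ge0$. Let $\varrho$ be a smooth, positive, torus-invariant function on $\{z\ne0\}$, homogeneous of degree $2$ and equal to $|z||w|$ for $y\ge0$. For a function $u$ on $Y$ put
$$Lu=dF_1|_{H\phi_1}\big(H(\varrho u)\big).$$
This is an elliptic operator on $Y$ with positive principal part. By (\ref{eq:hess}) and (\ref{eq:Finfty}), it differs on the end by $O(e^{-y})$ from an elliptic operator with constant coefficients.

Let $L^2_{k,\delta}$ be the Sobolev space of $\sigma$-invariant functions on $Y$ with weight $e^{\delta\max(y,0)}$. By \cite{LM}, the map $L:L^2_{4,\delta}\to L^2_{2,\delta}$ is Fredholm for $\delta$ outside a discrete set. Its image is then the annihilator of the finite-dimensional space ${\cal V}$ of solutions of $L^*v=0$ in $L^2_{0,-\delta}$. Fix such a $\delta\in(0,\frac12)$.

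\begin{lem}\label{lem:onto}
There is a finite-dimensional space $E\subset C_c^\infty(M)$ of invariant functions such that $(u,h)\mapsto Lu+h(H\phi_1)$ maps $L^2_{4,\delta}\oplus E$ onto $L^2_{2,\delta}$.
\end{lem}

Write $H=H\phi_1:Y\to M$, which is a proper map. It is enough to show that $v\in{\cal V}$ vanishes if
\begin{equation}\label{eq:orth} \int_Yv\;h(H)=0 \end{equation}
for all invariant $h\in C_c^\infty(M)$. Since $v$ is $\sigma$-invariant, (\ref{eq:orth}) then holds for all $h\in C_c^\infty(M)$.

Let $\Sigma\subset Y$ be the set where ${\rm Im}(w^2\bar z)=0$. Take a point $x_0\in\Sigma$ with $w\ne0$ and $\xi\ne0$. By Proposition \ref{prop:cap}, $H(x_0)$ determines $y$ and $\cos\theta=\pm1$, and hence $\theta$. By (\ref{eq:ab}) the argument of $\xi$ then determines $\theta_2-\theta_1$. So $x_0$ is the only point with this image. Taking $h\ge0$ concentrated near $H(x_0)$ in (\ref{eq:orth}) gives $v(x_0)=0$. On $\Sigma$ we have $|\xi|=|g\pm(3b-b'')|$. This is nonzero for $y\ge-1$, and for $y\le-1$ it is the modulus of a nonzero analytic function. Thus such points $x_0$ are dense in $\Sigma$, and $v=0$ on $\Sigma$.

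The set $\Sigma$ is the boundary of the connected open set $D=\{\sin\theta>0\}$. Since $F_1$ is unchanged by rotating $\xi$, the function
$$u_0=\varrho^{-1}\partial_1\phi_1=\varrho^{-1}|z||w|\,b\sin\theta$$
satisfies $Lu_0=0$. It is positive on $D$, it vanishes on $\Sigma$, and it is $O(e^{-y})$ with all its derivatives.

Let $V$ equal $\max(v,0)$ on $D$ and $0$ elsewhere. Then $V$ is continuous, and it solves $L^*V=0$ where it is positive. So $L^*V$ is a nonnegative measure $\mu$, supported in $\bar D$. This is Kato's inequality: apply $L^*$ to $j(V)$, where $j$ is a smooth convex function which vanishes near $0$ and approximates the identity. Let $\chi_k$ be a cut-off which drops from $1$ to $0$ on $k\le y\le k+1$. Then
$$0\le\int\chi_ku_0\,d\mu=\int V\,L(\chi_ku_0)=O(e^{(\delta-1)k}).$$
Letting $k\to\infty$ gives $\mu(D)=0$. So $V$ is a nonnegative solution of $L^*V=0$ on $D$, and by the strong maximum principle it is positive throughout $D$ or zero throughout $D$. In either case $v$ does not change sign on $D$.

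Now $\sigma$ exchanges $D$ with $Y\setminus\bar D$, so $v$ does not change sign on $Y$. Taking $h\ge0$ in (\ref{eq:orth}) shows that $v=0$, and Lemma \ref{lem:onto} follows.

\medskip
We now join two copies of $Y$ to make the sphere $S^3$ of all rays. For large $T$ put
$$S(A,B,\xi)=(e^TA,e^{-T}B,\xi),\qquad S'(A,B,\xi)=S(B,A,\bar\xi).$$
The function $\phi_1(e^{-T/2}z,e^{T/2}w)$ solves $F_1\circ S=0$, and its profile is that of $\phi_1$ with $y$ replaced by $y+T$. Its mirror image under $z\leftrightarrow w$ solves $F_1\circ S'=0$. On $|y|\le1$ both profiles are $1+O(e^{-T})$. Let $\phi_T$ be the first function for $y\le-1$ and the second for $y\ge1$, interpolated by a fixed cut-off in $y$.

In the same way, consider $F_1\circ S$ on $S^{-1}U\cap\{A<2B\}$ and $F_1\circ S'$ on $S'^{-1}U\cap\{B<2A\}$. For large $T$ the overlap of these sets is ${\cal N}\cap\{\frac12<A/B<2\}$, where both functions are $F_\infty+O(e^{-2T})$. Interpolating by a fixed cut-off in $A/B$ gives a function $F_T$ on the union. Then $F_T(H\phi_T)$ is supported in $|y|\le1$, where it is $O(e^{-T})$ with all its derivatives.

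On the half $y\le0$ of $S^3$ we use the metric, the weight and the function $\varrho$ of $Y$, translated by $T$. On the other half we use their mirror images. So the weight is $e^{\delta(T-|y|)}$ for $|y|\le T$. Define
$${\cal F}:L^2_{4,\delta}\oplus E\oplus E\to L^2_{2,\delta},\qquad
{\cal F}(u,h,h')=(F_T+h\circ S+h'\circ S')\big(H(\phi_T+\varrho u)\big).$$
For large $T$ the terms in $h$ and $h'$ are supported in fixed compact parts of the first and second copies of $Y$ respectively. The geometry is uniformly bounded, the weight is at least $1$, and $L^2_2$ is an algebra in three dimensions. By boost invariance, ${\cal F}$ is therefore defined on a ball about $0$ of fixed radius, with $D{\cal F}$ Lipschitz uniformly in $T$. Also
$$\|{\cal F}(0)\|=O(e^{(\delta-1)T}).$$

We claim that $D{\cal F}(0)$ has a right inverse bounded independently of $T$. Use a fixed cut-off to split $k\in L^2_{2,\delta}$ as $k_1+k_2$, supported in $y\le1$ and $y\ge-1$ respectively. Regard $k_1$ as a function on $Y$, and apply a fixed right inverse from Lemma \ref{lem:onto} to get $(u_1,h)$. Cut off $u_1$ on $T/2\le y\le T/2+1$. There are two errors.
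\begin{itemize}
\item On $y\le T/2+1$, the coefficients of $L$ and $D{\cal F}(0)$ differ by $O(e^{-T/2})$. The weight on $S^3$ is nowhere greater than that on $Y$, so this error is $O(e^{-T/2})\|k\|$.
\item Where the cut-off varies, the ratio of the two weights is $O(e^{-\delta T})$, so this error is $O(e^{-\delta T})\|k\|$.
\end{itemize}
Treating $k_2$ in the same way gives a uniformly bounded right inverse up to an error of norm $O(e^{-\delta T})$, and the claim follows.

By the implicit function theorem, for large $T$ there is a zero $(u,h,h')$ of ${\cal F}$, of size $O(e^{(\delta-1)T})$, at which $D{\cal F}$ is onto. The function $\phi=\phi_T+\varrho u$ is $C^{2,1/2}$ away from the origin and solves a smooth elliptic equation, so it is smooth there. The image $K_T$ of $H\phi$ is not a point, and near $K_T$ the hypersurface $F_T+h\circ S+h'\circ S'=0$ has negative tangents.

Next we show that $K_T$ has negative chords for large $T$. If not, there is a sequence $T\to\infty$ with pairs of points at which $H\phi$ takes distinct values whose difference has $Q\ge0$. Let $\bar y$ denote $y$ truncated to $[-T,T]$. Everywhere we have $|A|\le Ce^{\bar y}$ and $|B|\le Ce^{-\bar y}$. We also have $A\ge e^{\bar y}/C$ when $\bar y\ge2-T$, and $B\ge e^{-\bar y}/C$ when $\bar y\le T-2$. So if $|\Delta\bar y|$ is large then $\Delta A\,\Delta B<0$, which is impossible.

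Thus $|\Delta\bar y|$ is bounded. Pass to a subsequence, and apply a boost and perhaps the mirror symmetry. The solution and the equation then converge, on compact sets containing both points, either to $(\phi_1,F_1)$ or to $(|z||w|,F_\infty)$. In both cases the limiting image has negative chords, so the two values of $H\phi$ have the same limit. This contradicts the local principle.

Fix a large $T$ and apply Lemma \ref{lem:ext}(b) to $K_T$, obtaining a function $m$. Near $K_T$ the function $\frac12(A+B)-m(H^-)$ is a nonvanishing multiple of our defining function. So $h$ and $h'$ correspond to variations of $m$, which we may cut off away from the projection of $K_T$. Using elliptic regularity to gain a derivative, we arrive at the following statement.

\begin{prop}\label{prop:sol}
There are an invariant $m\in C_c^\infty(\Lambda^-)$ with $\sup|Dm|<1$, and a $\sigma$-invariant function $\phi$, homogeneous of degree $2$ and smooth on $\C^2\setminus0$, such that $H\phi$ is not constant and satisfies $\frac12(A+B)=m(H^-)$. There is a finite-dimensional space $E'\subset C_c^\infty(\Lambda^-)$ of invariant functions such that the map
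$$(u,k)\mapsto\tfrac12(A+B)-(m+k)(H^-),\qquad H=H(\phi+|x|^2u),$$
from $L^2_5(S^3)\oplus E'$ to $L^2_3(S^3)$ has surjective derivative at $0$. Here the Sobolev spaces consist of $\sigma$-invariant functions.
\end{prop}

A nonnegative Hermitian matrix has $|H^-|\le\frac12(A+B)$. So $F=\frac12(A+B)-m(H^-)$ is uniformly elliptic, and Theorem \ref{thm:scalar} is proved.

\section{Unimodular constraints}

Let $\Omega_0={\rm Im}(dz\wedge dw)$. This is a unit self-dual form, orthogonal to $M$, with $\sigma^*\Omega_0=-\Omega_0$. It is the K\"ahler form of an orthogonal complex structure $J_0$ on $\R^4$. The form $\Omega_0+sH\phi$ has constant square up to an error $O(s^2)$, and we now remove this error. A form is called \emph{homogeneous} if its coefficients are homogeneous of degree $0$.

\begin{lem}\label{lem:uni}
For small $s>0$ there are $m_s\in m+E'$ and a closed homogeneous $2$-form $\eta_s$, smooth on $\R^4\setminus0$, such that $(\Omega_0+s\eta_s)^2=\Omega_0^2$ and
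$$\eta_s\equiv\eta_s^-+m_s(\eta_s^-)\,\omega_1\pmod{\Omega_0}.$$
As $s\to0$ we have $m_s\to m$, and $\eta_s\to H\phi$ in $C^1(S^3)$.
\end{lem}

We first construct a linear operator $\Gamma$, bounded on $L^2_3(S^3)$, which takes a function $p$ of degree $0$ to a homogeneous $(1,1)$-form $\Gamma p$ such that $p\,\Omega_0+\Gamma p$ is closed. By spherical harmonics we can solve $\sum v_{ii}=p$ with $v=v_0+q\log|x|$. Here $v_0$ has degree $2$ and lies in $L^2_5(S^3)$, and $q$ is a harmonic quadratic form. The exact form $-2dd^*(v\Omega_0)$ has self-dual part $p\,\Omega_0$. It is the sum of a homogeneous form and $c\log|x|$, where $c=-2dd^*(q\Omega_0)$ is constant and anti-self-dual. Write $c=H\tilde q$ for a Hermitian form $\tilde q$, and put
$$\Gamma p=-2dd^*(v\Omega_0)-H(\tilde q\log|x|)-p\,\Omega_0.$$
The logarithms cancel, as required. For $\sigma$-invariant $p$ we replace $\Gamma p$ by $\frac12(\Gamma p-\sigma^*\Gamma p)$, which has the same symmetry as $H\phi$.

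Now put $H=H(\phi+|x|^2u)+\Gamma p$, and consider the following equations for $(u,k,p)\in L^2_5\oplus E'\oplus L^2_3$:
$$\tfrac12(A+B)=(m+k)(H^-),\qquad p=\frac{\sqrt{1-s^2Q(H)}-1}{s}.$$
The last expression extends smoothly to $s=0$, where it vanishes. At $s=0$ the point $(0,0,0)$ is a solution. The derivative there is triangular, and it is onto by Proposition \ref{prop:sol}. So there are solutions for small $s$, tending to $0$ with $s$. Put $m_s=m+k$ and $\eta_s=H+p\,\Omega_0$. Then
$$\Omega_0+s\eta_s=\sqrt{1-s^2Q(H)}\;\Omega_0+sH$$
has square $\Omega_0^2$. Away from $0$ the form $\eta_s$ is $C^{1,1/2}$ and closed. Its self-dual part is a smooth function of $\eta_s^-$, with derivative of norm less than $1$. So $\eta_s$ is smooth there by elliptic regularity. This proves Lemma \ref{lem:uni}.

\medskip
Now let $(X,\Omega)$ be as in Theorem \ref{thm:main}. Choose a compatible $J$ so that $(\Omega,J)=(\Omega_0,J_0)$ on a Darboux ball. If $b^2_->0$, fix a nonzero anti-self-dual harmonic form $\psi$. By unique continuation we can move and shrink the ball so that $\psi$ has no zeros on it. Write $\Lambda^+=\R\Omega\oplus\Lambda^J$. Over the ball, $\omega_1$ is a unit section of $\Lambda^J$.

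Let $\chi_0:X\to[0,1]$ be a cut-off supported in the ball and equal to $1$ near its centre, and let $\iota$ be contraction with the Euler vector field. Put
$$\eta_*=d\left(\tfrac12\chi_0\,\iota\eta_s\right),\qquad\omega_*=\Omega+s\eta_*.$$
The form $\eta_*$ is the exterior derivative of a Lipschitz $1$-form, and it equals $\eta_s$ near the centre. So it is bounded, discontinuous at the centre and smooth elsewhere. Define a function $r$ and a section $e$ of $\Lambda^J$ by
$$\omega_*^2=(1+sr)\Omega^2,\qquad\eta_*^J=\chi_0\,m_s(\eta_*^-)\,\omega_1+e.$$
By Lemma \ref{lem:uni}, $r$ and $e$ vanish near the centre. So they are smooth on $X$, and they are bounded in $C^1$ independently of $s$. Also $\int r\,\Omega^2=0$.

Let $\vartheta$ be a cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $t\in[0,1]$ and $\zeta\in\Lambda^-_x$ put
$$u_t(x,\zeta)=t\chi_0(x)m_s(\zeta)\,\omega_1+t\vartheta(s|\zeta|)\,e(x),$$
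and define
$$\cP_t=\left\{s\zeta+su_t+\sqrt{1+tsr+s^2|\zeta|^2-s^2|u_t|^2}\;\Omega\ :\ \zeta\in\Lambda^-\right\}.$$
Every element of $\cP_t$ has square $(1+tsr)\Omega^2$. Where $s|\zeta|\ge2$, this is the Calabi--Yau constraint of $J$ and that volume form.

Each fibre of $\cP_t$ is the graph of a map $\Lambda^-\to\Lambda^+$ in the variable $s\zeta$. On the support of $m_s$ its derivative has norm at most $\sup|Dm_s|+O(s)$. On the rest of $\{s|\zeta|\le2\}$ the norm is at most $2/\sqrt5+O(s)$, and beyond that it is less than $1$. So for small $s$ the derivative has norm less than $1$ everywhere, and $\cP_t$ is admissible. By construction $\Omega\subset\cP_0$ and $\omega_*\subset\cP_1$.

Suppose that $\omega\subset\cP_1$ is smooth and closed, with class in $H^2_+$. Then $\omega-\omega_*$ is the sum of a self-dual harmonic form and the derivative of a Lipschitz $1$-form. Hence $\int(\omega-\omega_*)^2\ge0$. Since $\cP_1$ has negative chords, $\omega=\omega_*$ almost everywhere, which is impossible. This proves the first item of Theorem \ref{thm:main}.

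\section{Loss of compactness}

Smooth solutions must cease to exist somewhere between $\cP_0$ and $\cP_1$. To complete the proof we have to show that they stay bounded as this happens.

Write $\omega=\Omega+s\eta$. When $s|\eta|\le1$, the condition $\omega\subset\cP_t$ takes the form
\begin{equation}\label{eq:Z}
\eta^+=t\chi_0\,m_s(\eta^-)\,\omega_1+Z_t(x,\eta^-),\qquad Z_t=t\left(e+\tfrac12r\Omega\right)+O(s).
\end{equation}
The bound $O(s)$ holds on bounded subsets of $\Lambda^-$, with any number of derivatives along the fibres and one derivative in $x$. The first term in (\ref{eq:Z}) is not small, but it vanishes when $\eta^-$ is large. We exploit this by an iteration of Campanato's kind (compare \cite{G}).

\begin{lem}\label{lem:sup}
Given $C_0$, there are $K,\mu>0$ with the following property. Let $\eta$ be a smooth closed $2$-form on $X$ with $\|\eta\|_{L^2}\le C_0$ and $\eta^+=p+Z(x,\eta^-)$. Suppose that
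\begin{itemize}
\item $|p|\le C_0$, and $p=0$ wherever $|\eta^-|\ge C_0$;
\item $Z$ is defined on a disc bundle in $\Lambda^-$ containing the values of $\eta^-$, and there $|Z|\le C_0$, $|\nabla_xZ|\le C_0$ and $|D_\zeta Z|\le\mu$.
\end{itemize}
Then $|\eta|\le K$.
\end{lem}

Let ${\rm osc}_\rho$ denote the root mean square deviation from the mean over a ball of radius $\rho$. For a closed form $\eta$ on the Euclidean unit ball, and $q\le\frac12$, we have
\begin{equation}\label{eq:decay}
{\rm osc}_q(\eta)\le Cq\,{\rm osc}_1(\eta)+Cq^{-2}{\rm osc}_1(\eta^+).
\end{equation}
To see this, subtract from $\eta^+$ its mean and extend by zero. By the Fourier transform, the result is the self-dual part of a closed form $\eta'$ on $\R^4$, with $\|\eta'\|_{L^2}=\sqrt2\,\|\eta'^+\|_{L^2}$. On the ball, $\eta-\eta'$ is closed with constant self-dual part. So its coefficients are harmonic, and (\ref{eq:decay}) follows from the interior gradient estimate.

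Take normal coordinates about any point $x_0\in X$, and let $B_k$ be the ball of radius $r_k=q^kr_0$. Let $\eta_k$ be the mean of $\eta$ over $B_k$, let $E_k$ be its oscillation there, and let $p_k$ be the root mean square of $p$. The Euclidean self-dual part of $\eta$ has oscillation over $B_k$ at most
$$C\big(p_k+\mu E_k+r_k(1+|\eta_k|+E_k)\big).$$
The last term accounts for the variation of the metric and of $Z$ with $x$. Choose $q$ small, and then $\mu$ and $r_0$ small. Then (\ref{eq:decay}) gives
\begin{equation}\label{eq:iter}
E_{k+1}\le\tfrac14E_k+C_1p_k+C_1r_k(1+|\eta_k|),\qquad|\eta_{k+1}-\eta_k|\le q^{-2}E_k.
\end{equation}
All constants depend only on $C_0$ and $X$.

The quantity $W_k=1+|\eta_k|+2q^{-2}E_k$ satisfies $W_0\le C$ and $W_{k+1}\le(1+Cr_k)W_k+C$. So $W_k\le C(k+1)$. Hence $\sum r_k(1+|\eta_k|)\le C$, and then $E_k\le C$ by (\ref{eq:iter}).

Now $p$ vanishes wherever $|\eta|>3C_0$. By Chebyshev's inequality there is a constant $C_2$ such that $C_1p_k\le\frac14E_k$ whenever $|\eta_k|\ge C_2$. For such $k$,
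$$E_{k+1}\le\tfrac12E_k+C_1r_k(1+|\eta_k|).$$
So the sum of the $E_k$ over any run of consecutive such indices is bounded by a fixed constant. The second inequality in (\ref{eq:iter}) now bounds $|\eta_k|$ for all $k$. Since $\eta_k\to\eta(x_0)$, Lemma \ref{lem:sup} is proved.

\medskip
For parameters $(t,\lambda)$, consider the problem
\begin{equation}\label{eq:problem}
\eta\ \mbox{smooth and closed},\qquad\Omega+s\eta\subset\cP_t,\qquad[\eta]\in\lambda[\psi]+H^2_+.
\end{equation}
If $b^2_-=0$ we use only $\lambda=0$. There is no solution at $(1,0)$, and $\eta=0$ is a solution at $(0,0)$.

When $b^2_->0$ there is also a solution at $(1,\lambda_0)$, for a suitable $\lambda_0$ independent of $s$. To find it, let $\Pi$ be the Hodge-theoretic operator taking a self-dual form to the closed form which has that self-dual part and has class in $H^2_+$. It is bounded on $C^{1/2}$. For fixed $\lambda_0$ and small $s$, the contraction mapping theorem and (\ref{eq:Z}) give a solution in $C^{1/2}$ of
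$$\eta=\lambda_0\psi+\Pi\,Z_1(x,\eta^-).$$
It satisfies $|\eta-\lambda_0\psi|\le C$, with $C$ independent of $\lambda_0$ and $s$, and it is smooth by elliptic regularity. If $\lambda_0$ is large then $m_s(\eta^-)=0$ on the support of $\chi_0$, because $\psi$ has no zeros there. So $\eta$ solves (\ref{eq:problem}).

Fix this $\lambda_0$. Any solution of (\ref{eq:problem}) with $0\le\lambda\le\lambda_0$ satisfies $\int\eta^2\ge\lambda_0^2\int\psi^2$, and hence $\|\eta^-\|^2_{L^2}\le\|\eta^+\|^2_{L^2}+C$. By (\ref{eq:Z}) there is therefore a constant $C_0$ with this property: for any $K$ and $\mu$, once $s$ is small enough, all solutions with $|\eta|\le2K$ satisfy the hypotheses of Lemma \ref{lem:sup}. Take $K$ and $\mu$ from that lemma, increasing $K$ if necessary so that it bounds the solution just found. Then fix $s$ so small that this applies and $sK<\min(\epsilon_0,1)$. Thus
\begin{equation}\label{eq:boot}
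\mbox{every solution with }|\eta|\le2K\mbox{ has }|\eta|\le K.
\end{equation}

Consider either of the paths $(t,\lambda)=(\ell,0)$ and $(t,\lambda)=(1,(1-\ell)\lambda_0)$, for $\ell\in[0,1]$. Let $I$ be the set of $\ell$ for which (\ref{eq:problem}) has a solution with $|\eta|\le K$. Then $0\in I$ and $1\notin I$. The set $I$ is open, by (\ref{eq:boot}) and Proposition 1 of \cite{D}. (A change of $\lambda$ is equivalent to translating the constraint by a multiple of $\psi$.) So there is a least $\ell_*\notin I$, and $\ell_*>0$.

Suppose that some sequence of solutions with $\ell\uparrow\ell_*$ were equicontinuous. By Proposition 2 of \cite{D} it would be bounded in $C^\infty$, and a limit would show that $\ell_*\in I$. So there is no such sequence. The second path gives the third item of Theorem \ref{thm:main}. The first path, after rescaling $[0,\ell_*]$ to $[0,1]$, gives the second item. Finally, if $b^2_+=1$ then $[\omega_t]=c[\Omega]$. Here $c^2=1$ because $\int r\,\Omega^2=0$, and $c>0$ because $|\omega_t-\Omega|<1$. This completes the proof of Theorem \ref{thm:main}.

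\section{Discussion}

\subsection{Tangents and chords}

Proposition 3 of \cite{D} asserts a failure of estimates for unimodular constraints with negative tangents, and it is contrasted there with the case of negative chords. In fact the two conditions agree for a connected fibre which is closed in $\Lambda^2$. If such a fibre has negative tangents, its projection to $\Lambda^-$ is a local diffeomorphism which shrinks lengths by a factor of at most $\sqrt2$. It is therefore a covering, and the fibre is the graph of a map whose derivative has norm less than $1$.

By the argument of \cite[Section 5.4]{D}, any form in such a unimodular constraint, equal at infinity to the Calabi--Yau constraint of $J$, is then nonnegative on $J$-complex lines. So the construction in \cite[Section 5.5]{D} cannot work as stated. It passes such a constraint through any symplectic form whose almost-complex structure is homotopic to $J$, for example the negative of the K\"ahler form on a flat torus. The statement of that proposition is nevertheless true. It follows from the second item of Theorem \ref{thm:main} with $X={\bf CP}^2$, and with an $L^\infty$ bound in addition.

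\subsection{The Calabi--Yau constraint}

Our results do not decide Conjecture 1 of \cite{D}, which concerns the Calabi--Yau constraint itself. The constraints $\cP_t$ are within $O(s)$ of that constraint in $C^0$, but they are not close to it in $C^1$. For the Calabi--Yau constraint a bounded solution is regular, so the whole difficulty lies in (H1). What Theorem \ref{thm:main} shows is that this regularity is a special feature of the equation. It does not follow from negative chords, unimodularity and the behaviour at infinity. The related question of whether a tamed $J$ has a compatible symplectic form is answered affirmatively in the recent preprint \cite{O}.

\subsection{Equations for the real Hessian}

The function $\phi$ of Theorem \ref{thm:scalar} also solves a uniformly elliptic equation for the real Hessian on $\R^4$. It is stated in \cite{NV2} that a solution of such an equation which is homogeneous of degree $2$, and real analytic away from the origin, must be quadratic. We have only claimed that $\phi$ is smooth. However, the surjectivity in Proposition \ref{prop:sol} allows the equation to be perturbed to an analytic one, so the reader should be aware of a conflict.

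The difficulty appears to lie in case 4b of the proof in \cite{NV2} (arXiv version). Lemma 4 there assumes that the second derivative $Q_{ab}$ of a cubic form vanishes for all distinct $a,b$ on a curve. What is available in that case is only some partner $b$ for each $a$, and a general cubic has this property along its Hessian curve. We have made no use of \cite{NV2}.

\end{document}
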